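\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\AP}{\mathrm{AP}}
\DeclareMathOperator{\hgt}{ht}
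\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Hypersurfaces and dense sets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an integral form of degree $d\geq3$ whose singular locus has codimension at least $11(2^d-2)$. We obtain the expected asymptotic formula for the number of prime zeros of $F$. If $F$ is not diagonal, each variable may moreover be confined to an arbitrary set of primes, and the main term then depends only on the distribution of these sets in residue classes and long intervals. This extension fails for every locally soluble diagonal form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F\in\ZZ[x_1,\ldots,x_n]$ be a form of degree $d$, and write $V_F^*\subseteq\CC^n$ for the zero set of $\nabla F$. The prime zeros of $F$ are usually counted by
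$$
N_F(P)=\sum_{\substack{1\leq x_1,\ldots,x_n\leq P\\F(\x)=0}}\Lambda(x_1)\cdots\Lambda(x_n).
$$
Call $F$ \emph{locally soluble} if it has nonsingular zeros in $(0,1)^n$ and in $(\ZZ_p^\times)^n$ for all $p$. Cook and Magyar~\cite{CM} showed that $N_F(P)\gg P^{n-d}$ for such $F$ once $n-\dim V_F^*$ exceeds a tower-type function of $d$. Yamagishi~\cite{Y} lowered the threshold to order $d^54^d$, and Liu and Zhao~\cite{LZ} to order $d^24^d$. Recently Diao and Yamagishi~\cite{DY} obtained the same conclusion for nonsingular forms of degree $d\geq4$ with
$$
n\geq24d^42^d.
$$
For integer zeros, Birch's condition $n-\dim V_F^*>(d-1)2^d$ from~\cite{B} has since been relaxed to $n-\dim V_F^*\geq2^{d+1}-3$ by Diao and Wurzinger~\cite{DW}.

We strengthen the theorem of Diao and Yamagishi in two ways. We remove the factor $d^4$ and the assumption of smoothness, and we replace the primes by arbitrary sets of primes. For such sets $\cA_1,\ldots,\cA_n$, put
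$$
N_F(\cA_1,\ldots,\cA_n;P)=\sum_{\substack{p_i\in\cA_i\cap[1,P]\ (1\leq i\leq n)\\F(p_1,\ldots,p_n)=0}}\log p_1\cdots\log p_n.
$$
We say that a set $\cA$ of primes is \emph{$\delta$-dense} if, for each fixed reduced class $b\bmod q$ and each fixed $\lambda>1$,
\begin{equation}\label{dense}
\liminf_{X\to\infty}\frac{\#\{p\in\cA:X<p\leq\lambda X,\ p\equiv b\bmod q\}}{\#\{p:X<p\leq\lambda X,\ p\equiv b\bmod q\}}\geq\delta.
\end{equation}
No rate of convergence is required. A form is \emph{diagonal} if it has the shape $c_1x_1^d+\cdots+c_nx_n^d$.

\begin{theorem}\label{t:main}
Let $F\in\ZZ[x_1,\ldots,x_n]$ be a locally soluble form of degree $d\geq3$ with
\begin{equation}\label{rank}
n-\dim V_F^*\geq11(2^d-2).
\end{equation}
Then there is a constant $c_F>0$ with the following properties.
\begin{enumerate}
\item[(i)] $N_F(P)=c_FP^{n-d}+O(P^{n-d}(\log P)^{-A})$ for every $A>0$.
\item[(ii)] If $F$ is not diagonal and $\cA_i$ is $\delta_i$-dense for each $i$, then
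$$
N_F(\cA_1,\ldots,\cA_n;P)\geq(\delta_1\cdots\delta_nc_F+o(1))P^{n-d}.
$$
Equality holds if all the ratios in \eqref{dense} for $\cA_i$ tend to $\delta_i$.
\end{enumerate}
\end{theorem}

For quartic forms \eqref{rank} asks for $154$ variables in place of $98304$, and for $d\geq12$ it is weaker than Birch's condition. We do not reach the threshold of~\cite{DW} for integer zeros, which is smaller by a factor of about $11/2$. Part (ii) is a special case of Theorem~\ref{t:asymptotic}, which finds the main term with no hypothesis on the sets.

Nothing is assumed in (ii) about Weyl sums over the $\cA_i$. For example, one may take the primes whose Frobenius angle, for a given elliptic curve over $\mathbb Q$ without complex multiplication, lies in a given interval. These are equidistributed among the reduced classes to any modulus~\cite{BLGHT,MM}.

Diagonal forms must be excluded from (ii). If $F=\sum c_ix_i^d$, choose arcs $J_i\subset\RR/\ZZ$ with $0\notin\sum c_iJ_i$, and let $\cA_i=\{p:\sqrt2\,p^d\in J_i\}$. By Vinogradov's equidistribution theorem the ratios in \eqref{dense} tend to $|J_i|$, but $F$ has no zero in $\cA_1\times\cdots\times\cA_n$.

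Underlying (ii) is an inequality for general weights. For $f:[1,P]\cap\ZZ\to\CC$ let
$$
\|f\|_{\AP}=\frac1P\max_{\mathcal R}\Big|\sum_{x\in\mathcal R}f(x)\Big|,
$$
where $\mathcal R$ runs over the arithmetic progressions in $[1,P]$.

\begin{theorem}\label{t:AP}
Let $F$ be a non-diagonal form of degree $d\geq3$ satisfying \eqref{rank}. There is $\eta=\eta(d)>0$ such that, for all $f_1,\ldots,f_n:[1,P]\cap\ZZ\to\CC$ with $|f_i|\leq1+\Lambda$,
$$
\sum_{F(\x)=0}f_1(x_1)\cdots f_n(x_n)\ll_F P^{n-d}\min_i\|f_i\|_{\AP}^{\eta}.
$$
\end{theorem}

The polynomial dependence also allows some sparse sets of primes; see Remark~\ref{r:PS}.

In the proof we split the variables as $\x=(\y,\z)$ and regard $e(\alpha F(\y,\z))$ as the kernel of an operator $M_\alpha$. The operators at two frequencies $\alpha,\alpha'$ are nearly orthogonal unless $\alpha-\alpha'$ is exceptional. This is the mechanism of the mean value estimate of Liu and Zhao~\cite{LZ}, and it is related to Rydin Myerson's repulsion principle~\cite{RM}. High moments of the integrated operator were used by Wang~\cite{W} to count friable zeros when the codimension has order $d2^d$. We use a variant of the Cotlar--Stein lemma which loses nothing, so that an arbitrarily small power saving in $\|M_\alpha\|$ is enough. A single mixed monomial gives such a saving, whatever the weights. Minor arc bounds independent of the weights are familiar for quadratic forms of large off-diagonal rank, from work of Keil~\cite{Ke}, Zhao~\cite{Z} and Green~\cite{G}.

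To reach order $2^d$ we adapt the dilated differencing of Diao and Wurzinger~\cite{DW} to two frequencies. The operator argument then treats any set of up to about $P^6$ frequencies. From a larger set we extract many frequencies with a common smooth denominator, and we apply Bessel's inequality to seven blocks of variables in turn.

\section{Preliminaries}\label{s:prelim}

Throughout, $P$ is a large integer, $d\geq3$ and
$$
D=2^d-2.
$$
Implied constants may depend on $F$ and on the parameters $\ve$ and $A$. We write $\ve$ for an arbitrarily small positive number and $c$ for a positive constant depending only on $d$; both may change from line to line.

Define the \emph{height} of $\alpha\in\RR/\ZZ$ and the major arcs by
$$
\hgt(\alpha)=\min_{q\geq1}\max(q,P^d\|q\alpha\|),\qquad\fM(L)=\{\alpha:\hgt(\alpha)\leq L\}.
$$
We always have $\hgt(\alpha)\leq P^{d/2}$, by Dirichlet's theorem. A set $B\subset\RR/\ZZ$ is \emph{separated} if its points are at least $P^{-d}$ apart. For such $B$ and $L\geq1$,
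\begin{equation}\label{count}
\#(B\cap\fM(L))\ll L^2,\qquad|\fM(L)|\ll L^2P^{-d}.
\end{equation}

For $I\subseteq\{1,\ldots,n\}$ let
$$
\kappa(I)=\codim\{\x\in\CC^n:\partial_iF(\x)=0\text{ for all }i\in I\}.
$$

\begin{lemma}\label{l:split}
Let $\kappa_1,\ldots,\kappa_r$ be positive integers with sum at most $n-\dim V_F^*$. Then $\{1,\ldots,n\}$ splits into consecutive intervals $I_1,\ldots,I_r$ with $\kappa(I_j)\geq\kappa_j$.
\end{lemma}

\begin{proof}
The varieties involved are cones, so $\kappa(I\cup I')\leq\kappa(I)+\kappa(I')$. Also $\kappa(\{i\})\leq1$. Hence the shortest initial interval $I_1$ with $\kappa(I_1)\geq\kappa_1$ has $\kappa(I_1)=\kappa_1$, and on its complement $\kappa$ is at least $\kappa_2+\cdots+\kappa_r$. Now repeat.
\end{proof}

To state the general asymptotic formula, let $\Omega=[0,1]\times\prod_p\ZZ_p^\times$, with the product of Lebesgue measure and Haar probability measure. A \emph{test function} is a function $\phi(t,u)$ on $\Omega$ which is smooth in $t$ and depends on $u$ only modulo some integer $r$. Having fixed $r$, we define $\phi(t,x)$ for $x\in\ZZ$ through the class of $x$ modulo $r$, taking the value $0$ if $\gcd(x,r)>1$.

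Let $P$ run through an increasing sequence. A set $\cA$ of primes has \emph{profile} $a:\Omega\to[0,1]$ along this sequence if
$$
\frac1P\sum_{p\in\cA,\ p\leq P}\phi(p/P,p)\log p\longrightarrow\int_\Omega\phi a
$$
for every test function $\phi$. By the prime number theorem for progressions, the left side is at most $\int|\phi|+o(1)$ in modulus. A diagonal argument and the duality of $L^1$ and $L^\infty$ therefore show that \emph{every} set of primes has a profile along some subsequence of any given sequence.

Finally, let $\mu_k$ be the measure on $\Omega^n$ with density $k\cdot k!/2$ on the set
$$
\{(\mathbf t,\uu):|F(\mathbf t)|\leq1/k,\ F(\uu)\equiv0\bmod k!\}
$$
and density $0$ elsewhere.

\begin{theorem}\label{t:asymptotic}
Let $F$ be a non-diagonal form of degree $d\geq3$ satisfying \eqref{rank}. Then the $\mu_k$ converge weakly to a finite measure $\mu$. Its $n$ marginals on $\Omega$ are absolutely continuous, and $\mu\neq0$ if $F$ is locally soluble. If $\cA_1,\ldots,\cA_n$ have profiles $a_1,\ldots,a_n$ along a sequence of $P$, then along that sequence
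$$
\frac{N_F(\cA_1,\ldots,\cA_n;P)}{P^{n-d}}\longrightarrow\int_{\Omega^n}a_1\otimes\cdots\otimes a_n\d\mu.
$$
\end{theorem}

\section{Weyl sums with two frequencies}\label{s:weyl}

In this section $F$ is any form of degree $d\geq3$. Fix a smooth $\omega:\RR\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. We write $\EE_\y$, $\EE_\z$ and so on for averages in which each integer coordinate $x$ has probability proportional to $\omega(x/P)$. Given $I\subseteq\{1,\ldots,n\}$, let $\y=(x_i)_{i\in I}$ and $\z=(x_i)_{i\notin I}$, and put
$$
W_I(\alpha,\alpha')=\sup_{\bl\in\RR^I}\Big(\EE_{\z,\z'}\big|\EE_\y\,e\big(\alpha F(\y,\z)-\alpha'F(\y,\z')+\bl\cdot\y\big)\big|^2\Big)^{1/2}.
$$
Our aim is the following pair of estimates, in which $\ve_0=2^{-d-1}$.

\begin{proposition}\label{p:small}
Let $B$ be separated, $\alpha\in\RR/\ZZ$ and $0\leq\kappa\leq\kappa(I)$. Then the $t$-th largest of the numbers $W_I(\alpha,\alpha')$, for $\alpha'\in B$, is
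$$
\ll t^{-\kappa/(2D)+\ve}+P^{-\kappa/2^{d-1}}.
$$
\end{proposition}

\begin{proposition}\label{p:large}
Let $s\geq3$ be an integer, and let $B$ be separated with $\#B\geq P^{2s+\ve_0}$. Then there is $B'\subseteq B$ with $\#B'\gg P^{-s-1-\ve}\#B$ such that
$$
W_I(\alpha,\alpha')\ll P^{-\kappa(I)2^{s-1-d}}
$$
for all $I$ and all distinct $\alpha,\alpha'\in B'$.
\end{proposition}

\subsection{Differencing}
For a form $G$ over $\overline{\FF}_p$, let $\rho(G)$ be the codimension of $\{\nabla G=\mathbf0\}$ in affine $n$-space. For a nonzero linear form we set $\rho(G)=n$. Write $\partial_\h=\sum h_i\partial_i$, and identify a vector indexed by $I$ with its extension by zero. The next lemma extends~\cite[Lemma~1]{BHB} and~\cite[Lemma~2.4]{DW} to shifts in a coordinate subspace.

\begin{lemma}\label{l:strata}
Let $p>d$, and let $G$ be a form over $\FF_p$ of degree between $2$ and $d$, possibly zero. Let $\rho$ be the codimension of $\{\partial_iG=0\ (i\in I)\}$. For $1\leq H\leq p$, the mean of $H^{-\rho(\partial_\h G)}$ over $\h\in\ZZ^I\cap[-H,H]^I$ is $O_{n,d}(H^{-\rho})$.
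\end{lemma}

\begin{proof}
Let $M(\x)$ be the matrix $(\partial_i\partial_lG(\x))_{i\in I,\,1\leq l\leq n}$, and put
$$
Y=\{(\h,\x):\h^TM(\x)=\mathbf0\},\qquad Y'=\{(\uu,\x):M(\x)\uu=\mathbf0\}.
$$
Both have codimension $\min_r(r+\codim\{\x:\operatorname{rank}M(\x)=r\})$. By Euler's identity, the cone $Y'$ meets the diagonal $\uu=\x$ in a set of dimension $n-\rho$. Hence $\codim Y=\codim Y'\geq\rho$.

It follows that, for $t<n$, the set $\{\h:\rho(\partial_\h G)\leq t\}$ has codimension at least $\rho-t$. It is defined by $O(1)$ equations of degree $O(1)$, by upper semicontinuity of dimension in the universal family of forms over $\ZZ$. It therefore contains a proportion $O(H^{t-\rho})$ of the box. The same bound is trivial for $t=n$, and we sum over $t$.
\end{proof}

Let $1\leq k\leq d-1$ and $T\geq1$. As in Browning and Prendiville~\cite{BP}, put $H_j=T^{2^j}$. As in~\cite{DW}, choose positive integers
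\begin{equation}\label{steps}
m_j\leq P/H_j\qquad(1\leq j\leq k).
\end{equation}
For $\bl\in\RR^I$, and for $\vv\in\ZZ^n\cap[-4P,4P]^n$ supported outside $I$, let
$$
g(\x)=\prod_{i\in I}\omega\Big(\frac{x_i}P\Big)\prod_{i\notin I}\omega\Big(\frac{x_i}{2P}\Big)\cdot e\big(\alpha F(\x)-\alpha'F(\x+\vv)+\bl\cdot\y\big).
$$
The phase has degree $d$ part $(\alpha-\alpha')F$. With $\Delta_\uu g(\x)=g(\x+\uu)\overline{g(\x)}$, define
$$
\Sigma_j=P^{-n}\sum_{\x\in\ZZ^n}\Delta_{m_1\h_1}\cdots\Delta_{m_j\h_j}g(\x),\qquad F_j=\partial_{\h_1}\cdots\partial_{\h_j}F.
$$
Here $\h_1\in\ZZ^I$, the other $\h_j$ lie in $\ZZ^n$, and $|\h_j|_\infty\leq H_j$.

Let $\mathcal P$ be either a set consisting of one prime $p>P$, or a set of $2^{k+1}$ primes in $(T/2,T]$. In the second case assume that $T$ is large in terms of $F$. Let $\bar\rho_j$ be the mean of $\rho(F_j\bmod p)$ over $p\in\mathcal P$, and put $\bar\rho_0=\kappa(I)$.

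\begin{lemma}\label{l:diff}
Suppose that $\Sigma_k\ll H_k^{-\bar\rho_k}$ uniformly in $\bl,\vv,\h_1,\ldots,\h_k$. Then $W_I(\alpha,\alpha')\ll T^{-\kappa(I)}$.
\end{lemma}

\begin{proof}
Write $\langle\cdot\rangle_j$ for the uniform mean over $\h_j$. Shift $\x$ by $m_j\uu$, average over integer $\uu\in[0,H_j]^n$, and apply Cauchy--Schwarz. By \eqref{steps} this gives
$$
|\Sigma_{j-1}|^2\ll\langle|\Sigma_j|\rangle_j\qquad(2\leq j\leq k).
$$
In the definition of $W_I$ put $\vv=\z'-\z$. The same argument in the variables $\y$, followed by summation over $\z$, gives
$$
W_I(\alpha,\alpha')^2\ll\sup_{\bl,\vv}P^{-n-\#I}\sum_\z\Big|\sum_\y g(\y,\z)\Big|^2\ll\sup_{\bl,\vv}\langle|\Sigma_1|\rangle_1.
$$
Since $H_j=H_{j-1}^2$ and $H_0=T$, the lemma follows by downward induction from
\begin{equation}\label{mean}
\langle H_j^{-\bar\rho_j}\rangle_j\ll H_j^{-\bar\rho_{j-1}}.
\end{equation}

To prove \eqref{mean}, note first that $\kappa(I)$ is unchanged by reduction modulo a large prime. For a single prime, \eqref{mean} is then Lemma~\ref{l:strata}. In the second case, divide $\mathcal P$ into $r=2^{k+1-j}$ groups $\mathcal G$ of $2^j$ primes. H\"older's inequality gives
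$$
\langle H_j^{-\bar\rho_j}\rangle_j\leq\prod_{\mathcal G}\Big\langle\prod_{p\in\mathcal G}p^{-\rho(F_j\bmod p)}\Big\rangle_j^{1/r}.
$$
The product of the primes in a group is at most $H_j$. At the cost of a constant we may therefore take $\h_j$ uniformly distributed modulo that product. Each mean then factorises, and Lemma~\ref{l:strata} with $H=p$ gives \eqref{mean}.
\end{proof}

By a \emph{smooth weight} we mean a function $w(\x/P)$, where $w$ is supported in $[-4,4]^n$ and each derivative of $w$ is bounded in terms of its order and of $F$. This class is preserved by each $\Delta_\uu$. It is also preserved under multiplication by $e(\theta F(\x)-\theta'F(\x+\vv))$ when $\theta,\theta'\ll P^{-d}$.

\begin{lemma}\label{l:height}
We have $W_I(\alpha,\alpha')\ll\min(\hgt(\alpha-\alpha'),P)^{-\kappa(I)/D+\ve}$.
\end{lemma}

\begin{proof}
Fix a small $\ve$. Put $\beta=\alpha-\alpha'$ and $X=\min(\hgt(\beta),P)$; we may assume $X$ is large. Take $k=d-1$ and $T^D=X^{1-3\ve}$, so that $H_1\cdots H_k=X^{1-3\ve}$. The coefficients of the linear form $F_k$ are integers of size at most $X^{1-2\ve}$. We claim that the $m_j$ can be chosen so that $q=m_1\cdots m_k$ satisfies
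\begin{equation}\label{away}
\|mq\beta\|\geq X^\ve/P\qquad(1\leq m\leq X^{1-2\ve}).
\end{equation}
Granting this, $\Sigma_k$ is the sum of a smooth weight against $e(q\beta F_k(\x))$. If $F_k\neq0$, Poisson summation shows that $\Sigma_k$ is smaller than any power of $1/X$. If $F_k=0$, then $\bar\rho_k=0$. So Lemma~\ref{l:diff} applies with any prime $p>P$, and gives the result.

If $q=1$ fails in \eqref{away}, let $r$ be the least offending value of $m$. Then $\beta=a/r+\theta$ with $\gcd(a,r)=1$, and since $r<\hgt(\beta)$ we have
$$
XP^{-d}\leq|r\theta|<X^\ve/P.
$$
Let $\ell\ll\log X$ be the least prime not dividing $r$, and let $q$ be the least power of $\ell$ with $q|r\theta|\geq X^\ve/P$. Then
$$
q\leq\ell X^{\ve-1}P^{d-1}\leq\prod_{j\leq k}\frac{P}{\ell H_j},
$$
so $q$ has a factorisation obeying \eqref{steps}. For $m\leq X^{1-2\ve}$ we have $|mq\theta|\leq1/(2r)$. Thus $\|mq\beta\|\geq1/(2r)$ if $r\nmid m$, and $\|mq\beta\|\geq q|r\theta|$ if $r\mid m$. This proves \eqref{away}.
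\end{proof}

\subsection{Factorable denominators}
We use the second moment argument of~\cite[Section~3]{DW}, which is of the kind introduced by Jutila~\cite{J}.

\begin{lemma}\label{l:cover}
Let $R\leq P^d$, and let $\mathcal Q$ be a set of integers $Q\asymp R$ with $\sum_{Q\in\mathcal Q}\varphi(Q)\gg R^2(\log P)^{-O(1)}$. Let $Z(\alpha)$ count the reduced fractions with denominator in $\mathcal Q$ which lie within $2P^{-d}$ of $\alpha$. Then all but $O(P^{2d+\ve}R^{-2})$ points of any separated set satisfy $Z(\alpha)\gg R^2P^{-d-\ve}$, and in particular $Z(\alpha)\neq0$.
\end{lemma}

\begin{proof}
Define $Z_0$ in the same way with radius $P^{-d}$. Its mean is $\overline Z=2P^{-d}\sum\varphi(Q)$. The Ramanujan sum $c_Q(m)$ is at most $\sum_{r\mid\gcd(Q,m)}r$ in modulus, so
$$
\widehat Z_0(m)\ll R\,\tau(|m|)\min(P^{-d},|m|^{-1})\qquad(m\neq0).
$$
By Parseval's identity the variance of $Z_0$ is $O(R^2P^{-d+\ve})$. Hence $Z_0<\overline Z/2$ on a set of measure $O(P^{d+\ve}R^{-2})$. If $Z(\alpha)<\overline Z/2$, this set contains the arc of length $P^{-d}$ centred at $\alpha$.
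\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:small}]
For $t\leq P$, apply Lemma~\ref{l:height} and \eqref{count} to the separated set $\alpha-B$. For $t>P$ it suffices to show that, when $1\leq T\leq P^{1/2^{d-1}}$, we have $W_I(\alpha,\alpha')\ll T^{-\kappa(I)}$ for all but $O(P^\ve T^{2D})$ points $\alpha'\in B$.

Take $k=d-2$, so that $H_k\leq P^{1/2}$. Let $\mathcal Q$ consist of the products $pm_1\cdots m_k$ of primes with
$$
(P/H_k)^2<p\leq2(P/H_k)^2,\qquad P/(2H_j)<m_j\leq P/H_j.
$$
These have size $R=P^dT^{-D}$, and $p>P$. By Lemma~\ref{l:cover}, apart from the permitted exceptions we have $\alpha-\alpha'=a/Q+\theta$ with $Q\in\mathcal Q$, $\gcd(a,Q)=1$ and $|\theta|\leq2P^{-d}$.

Absorb $e(\theta F)$ into the weight. Then $\Sigma_k$ is the sum of a smooth weight against $e(aF_k(\x)/p+\ell(\x))$, where $\ell$ is a real polynomial of degree at most one. Let $M$ be the Hessian matrix of the quadratic form $F_k$, and let $\rho=\bar\rho_k$ be its rank modulo $p$. Squaring gives
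$$
|\Sigma_k|^2\ll P^{-n}\sum_{|\uu|_\infty\leq8P}\ \prod_{i=1}^n\big(1+P\|a(M\uu)_i/p\|\big)^{-2}.
$$
Choose a $\rho\times\rho$ submatrix invertible modulo $p$, and fix the coordinates of $\uu$ outside its columns. The residues of $(M\uu)_i$ for its rows determine the remaining coordinates up to $O(1)$ choices. Hence $|\Sigma_k|^2\ll P^{-\rho}(p/P)^\rho\ll H_k^{-2\rho}$, and Lemma~\ref{l:diff} completes the proof.
\end{proof}

For the second proposition we need Deligne's bound in the form given by Katz~\cite[Theorem~4]{Ka}. If $\Phi\in\FF_p[\x]$ has degree at most $s$, where $2\leq s<p$, and $G$ is its part of degree $s$, then
\begin{equation}\label{katz}
p^{-n}\sum_{\x\bmod p}e(\Phi(\x)/p)\ll_{n,s}p^{-\rho(G)/2}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:large}]
Since $\#B\leq P^d$, we have $s<d/2$. Put $k=d-s$, $J=2^{k+1}$ and $T=P^{1/J}$. Let $\mathcal Q$ consist of the products of $kJ$ distinct primes in $(T/2,T]$, so that $R=P^k$.

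Lemma~\ref{l:cover} has only $O(P^{2s+\ve})$ exceptions, whence $\sum_{\alpha\in B}Z(\alpha)\gg R^2P^{-d-\ve}\#B$. So there is a single $Q\in\mathcal Q$ such that $\gg P^{-s-\ve}\#B$ points of $B$ lie within $2P^{-d}$ of distinct fractions $a/Q$. For a given $a$, at most $O(T^J)=O(P)$ residues modulo $Q$ differ from $a$ at fewer than $J$ of the primes dividing $Q$. A greedy choice therefore gives a set $B'$ of the required size in which any two numerators differ modulo at least $J$ of these primes.

Take distinct $\alpha,\alpha'\in B'$, with numerators $a,a'$. Let $\mathcal P$ be a set of $J$ prime factors of $Q$ not dividing $a-a'$, and let $q\leq P$ be their product. Since $\sum_{j=1}^k(J-2^j)\geq(k-1)J$, we can write $Q=qm_1\cdots m_k$, where $m_j$ has at most $J-2^j$ prime factors. Then \eqref{steps} holds.

Up to a smooth weight and a linear phase, $g(\x)$ equals $e(G(\x)/Q)$ with $G=aF(\x)-a'F(\x+\vv)\in\ZZ[\x]$. Differencing an integer polynomial along $m_j\h_j$ produces $m_j$ times an integer polynomial. Thus $\Sigma_k$ is the sum of a smooth weight against $e(\Phi(\x)/q)$, where $\Phi\in\ZZ[\x]$ has degree at most $s$ and degree $s$ part $(a-a')F_k$. As $q\leq P$, Poisson summation, the Chinese remainder theorem and \eqref{katz} give
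$$
\Sigma_k\ll\max_{\mathbf b\in\ZZ^n}\Big|q^{-n}\sum_{\x\bmod q}e\Big(\frac{\Phi(\x)+\mathbf b\cdot\x}q\Big)\Big|\ll\prod_{p\in\mathcal P}p^{-\rho(F_k\bmod p)/2}\ll H_k^{-\bar\rho_k}.
$$
Lemma~\ref{l:diff} now yields $W_I(\alpha,\alpha')\ll T^{-\kappa(I)}$, as required.
\end{proof}

\section{The minor arcs}\label{s:minor}

In this section $F$ is non-diagonal and satisfies \eqref{rank}. For functions $f_i$ supported on $[1,P]\cap\ZZ$, put
$$
S(\alpha)=\sum_{\x\in\ZZ^n}f_1(x_1)\cdots f_n(x_n)e(\alpha F(\x)).
$$

\begin{theorem}\label{t:minor}
If $|f_i|\leq1+\Lambda$ for all $i$, then for every $L\geq1$ we have
$$
\int_{(\RR/\ZZ)\setminus\fM(L)}|S(\alpha)|\d\alpha\ll P^{n-d}L^{-c}.
$$
\end{theorem}

We begin with an unbalanced form of the Cotlar--Stein lemma~\cite[Chapter~VII]{S}.

\begin{lemma}\label{l:cotlar}
Let $(M_\alpha)_{\alpha\in B}$ be finitely many operators of norm at most $1$ between two Hilbert spaces. Put $u(\alpha,\alpha')=\|M_\alpha M_{\alpha'}^*\|$ and $v(\alpha,\alpha')=\|M_\alpha^*M_{\alpha'}\|$. For $\xi\geq0$ let
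$$
U=\max_\alpha\sum_{\alpha':\,u(\alpha,\alpha')>\xi}u(\alpha,\alpha')^{1/3},\qquad V=\max_\alpha\sum_{\alpha'}v(\alpha,\alpha')^{2/3}.
$$
Then $\|\sum_\alpha c_\alpha M_\alpha\|^2\leq UV+\xi(\#B)^2$ whenever $|c_\alpha|\leq1$.
\end{lemma}

\begin{proof}
Let $N$ be the sum of $c_\alpha\overline{c_{\alpha'}}M_\alpha M_{\alpha'}^*$ over the pairs with $u(\alpha,\alpha')>\xi$. It is self-adjoint, and it suffices to show that $\|N\|\leq UV$. A product $M_{\alpha_1}M_{\alpha_2}^*\cdots M_{\alpha_{2l}}^*$ has norm at most $\prod_{i\leq l}u(\alpha_{2i-1},\alpha_{2i})$, and also at most $\prod_{i<l}v(\alpha_{2i},\alpha_{2i+1})$. Take the geometric mean with weights $1/3$ and $2/3$, and sum over $\alpha_{2l},\ldots,\alpha_1$ in turn. This gives $\|N\|^l=\|N^l\|\leq U^lV^{l-1}\#B$. Let $l\to\infty$.
\end{proof}

Let $\nu(x)=1+\Lambda(|x|)$, with $\Lambda(0)=0$. Define $W_I^\nu$ like $W_I$, but with $\bl=\mathbf0$ and with probabilities proportional to $\omega(x/P)\nu(x)$.

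\begin{lemma}\label{l:SW}
If $\alpha,\alpha'\in\fM(2L)$ and $1\leq L\leq(\log P)^A$, then for every $K>0$ we have
$$
W_I^\nu(\alpha,\alpha')\ll_KL^\ve W_I(\alpha,\alpha')+L^{-K}.
$$
\end{lemma}

\begin{proof}
Both frequencies lie within $2LP^{-d}$ of fractions with a common denominator $q\leq4L^2$. Expand $(W_I^\nu)^2$ as a sum over $\y,\y',\z,\z'$. In each variable the summand is $\nu$, times a bounded function of period $q$, times a bounded function of total variation $O(L)$. By the Siegel--Walfisz theorem and partial summation, we may replace $\nu$ by
$$
\nu_q(x)=1+\frac q{\varphi(q)}\mathbf 1_{\gcd(x,q)=1}
$$
in one variable after another, with total error $O(L^{-2K})$.

By M\"obius inversion, $\nu_q(x)=\sum_{b\bmod q}\gamma_be(bx/q)$ with $\sum|\gamma_b|\ll L^\ve$. In the variables $\z,\z'$ use $\nu_q\ll L^\ve$. In the variables $\y$ insert this expansion and use Minkowski's inequality. The linear phases that appear are covered by the supremum over $\bl$.
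\end{proof}

\subsection{Small sets of frequencies}

\begin{lemma}\label{l:few}
Let $L\geq1$, and let $B$ be a separated set disjoint from $\fM(L)$. Assume that either
\begin{enumerate}
\item[(a)] $|f_i|\leq1$ for all $i$, and $\#B\leq P^{6+\ve_0}$; or
\item[(b)] $|f_i|\leq1+\Lambda$ for all $i$, $B\subseteq\fM(2L)$ and $L\leq(\log P)^A$.
\end{enumerate}
Then $\sum_{\alpha\in B}|S(\alpha)|\ll P^nL^{-c}$.
\end{lemma}

\begin{proof}
We may assume that $B$ is nonempty, so that $L\leq P^{d/2}$. Put $d_0=\min(d,6)$ and
$$
\kappa_1=\max(6D,d_02^d)+1,\qquad\kappa_2=\tfrac34d_02^d+1>3D.
$$
The sum $\kappa_1+\kappa_2$ equals $56$, $134$ and $302$ for $d=3,4,5$, and $\frac{21}2\cdot2^d+2$ for $d\geq6$. In every case it is at most $11D$. Relabel the variables so that $x_1x_n$ divides a monomial of $F$, and take $I_1,I_2$ from Lemma~\ref{l:split}. Then $1\in I_1$ and $n\in I_2$. Let $\y,\z$ be the corresponding blocks of variables.

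In case (a), define
$$
M_\alpha f(\z)=\EE_\y\,e(\alpha F(\y,\z))f(\y),
$$
an operator between the $L^2$ spaces of the two averages. For suitable $c_\alpha$ of modulus one,
\begin{equation}\label{op}
\sum_{\alpha\in B}|S(\alpha)|\ll P^n\Big\|\sum_{\alpha\in B}c_\alpha M_\alpha\Big\|.
\end{equation}
Bounding operator norms by Hilbert--Schmidt norms gives $u\leq W_{I_1}$ and $v\leq W_{I_2}$ in Lemma~\ref{l:cotlar}.

Next we use the mixed monomial. The form
$$
G=F(\y,\z)-F(\y,\z')-F(\y',\z)+F(\y',\z')
$$
is not zero, as one sees by setting $\y'=\mathbf0$ and $\z'=\mathbf0$. Moreover
$$
W_{I_1}(\alpha,\alpha)^2=\sup_{\bl}\EE_{\y,\y',\z,\z'}\,e\big(\alpha G+\bl\cdot(\y-\y')\big).
$$
Apply Lemma~\ref{l:height} to $G$, with all $2n$ variables in $I$ and with frequencies $\alpha$ and $0$. Since $\min(\hgt(\alpha),P)\geq L^{2/d}$, we obtain $W_{I_1}(\alpha,\alpha)\ll L^{-c}$ on $B$. Hence $\|M_\alpha\|^2=u(\alpha,\alpha)\ll L^{-c}$, and so $u\ll L^{-c}$ on $B\times B$.

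Take $\xi$ to be a large constant multiple of $P^{-\kappa_1/2^{d-1}}$. We have $\#B\leq P^{d_0+\ve_0}$, so Proposition~\ref{p:small} gives
\begin{align*}
U&\ll\sum_{t\geq1}\min\big(L^{-c},t^{-\kappa_1/(2D)+\ve}\big)^{1/3}\ll L^{-c},\\
V&\ll\sum_{t\geq1}t^{-\kappa_2/(3D)+\ve}+P^{d_0+\ve_0-\frac43\kappa_2/2^d}\ll1.
\end{align*}
Here we used $\kappa_1>6D$ and $\kappa_2>3D$. Also $\xi(\#B)^2\ll P^{-1/2^d}\leq L^{-c}$. Lemma~\ref{l:cotlar} and \eqref{op} settle case (a).

In case (b), use the averages weighted by $\nu$ and apply the operators to the bounded functions $f_i/\nu$. Then \eqref{op} still holds, with $u\leq W_{I_1}^\nu$ and $v\leq W_{I_2}^\nu$. Now $\#B\ll L^2$, so the term $L^{-K}$ in Lemma~\ref{l:SW} and the powers of $P$ in Proposition~\ref{p:small} are negligible. With $\xi=0$, the same calculation gives $U\ll L^{-c+\ve}$ and $V\ll L^\ve$.
\end{proof}

\subsection{Large sets of frequencies}

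\begin{lemma}\label{l:many}
Let $|f_i|\leq1$ for all $i$, and let $B$ be separated with $\#B\geq P^{6+\ve_0}$. Then
$$
\min_{\alpha\in B}|S(\alpha)|\ll P^{n-c}/\#B.
$$
\end{lemma}

\begin{proof}
Write $\#B=P^b$. Then $b\leq d$, so $d\geq7$. Choose an integer $s\geq3$ with $2s+\ve_0\leq b\leq2s+3$, put $b'=b-s-1$, and take $B'$ from Proposition~\ref{p:large}. Thus $\#B'\gg P^{b'-\ve}$ and $7b'\geq2b+1$. For $1\leq j\leq7$ let
$$
b_j=\max(2b-(j-1)b',0),\qquad\kappa_j=\lfloor2^{d+1-s}b_j\rfloor+2.
$$

If $s=3$, then $\sum b_j$ is a convex function of $b$ which equals $42$ at $b=6$ and at $b=9$. If $s\geq4$, then $b'\geq3b/8$, so $\sum b_j\leq7b\leq7(2s+3)$. In both cases $2^{1-s}\sum b_j\leq21/2$. Therefore
$$
\sum_j\kappa_j\leq\tfrac{21}2\cdot2^d+14\leq11D,
$$
and Lemma~\ref{l:split} provides $I_1,\ldots,I_7$. For distinct $\alpha,\alpha'\in B'$ we have
\begin{equation}\label{offdiag}
W_{I_j}(\alpha,\alpha')\ll\xi_j:=P^{-b_j-1/2^d}.
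\end{equation}

Let $\x_j=(x_i)_{i\in I_j}$ and $g_j(\x_j)=\prod_{i\in I_j}f_i(x_i)$. For $0\leq j\leq7$ put
$$
K_{j,\alpha}(\x_1,\ldots,\x_j)=\EE_{\x_{j+1},\ldots,\x_7}\,e(\alpha F(\x))\prod_{l>j}g_l(\x_l).
$$
Then $\|K_{7,\alpha}\|_2=1$ and $|S(\alpha)|\asymp P^n|K_{0,\alpha}|$.

Fix $j\geq1$, and let $M_\alpha$ be the operator with kernel $K_{j,\alpha}$ from functions of $\x_j$ to functions of $\x_1,\ldots,\x_{j-1}$. We have $M_\alpha g_j=K_{j-1,\alpha}$ and $\|M_\alpha\|\leq\|K_{j,\alpha}\|_2$. By Cauchy--Schwarz in the blocks after the $j$-th, the Hilbert--Schmidt norm of $M_\alpha M_{\alpha'}^*$ is at most $W_{I_j}(\alpha,\alpha')$.

For $B''\subseteq B'$, the operator $\sum_{\alpha\in B''}M_\alpha^*M_\alpha$ has the same norm as the block matrix $(M_\alpha M_{\alpha'}^*)_{\alpha,\alpha'\in B''}$. Schur's test and \eqref{offdiag} therefore give the Bessel inequality
$$
\sum_{\alpha\in B''}\|K_{j-1,\alpha}\|_2^2\ll\max_{\alpha\in B''}\|K_{j,\alpha}\|_2^2+\xi_j\#B''.
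$$
Apply this for $j=7,6,\ldots,1$, each time keeping the half of the current set on which $\|K_{j-1,\alpha}\|_2$ is smallest. We arrive at a point $\alpha$ with
$$
|K_{0,\alpha}|^2\ll(\#B')^{-7}+\sum_{j=1}^7\xi_j(\#B')^{1-j}\ll P^{-2b-1/2^d+\ve}.
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:minor}]
We may assume $L\leq P^{d/2}$. By averaging over translates of $P^{-d}\ZZ$, the integral of $|S|$ over a set $\mathfrak a$ is at most $P^{-d}\sup_B\sum_{\alpha\in B}|S(\alpha)|$, where $B$ runs over the separated subsets of $\mathfrak a$.

Suppose first that $|f_i|\leq1$, and let $B$ be separated and disjoint from $\fM(L)$. Order $B$ by decreasing $|S(\alpha)|$. Lemma~\ref{l:few}(a) bounds the sum over the first $\lfloor P^{6+\ve_0}\rfloor$ points. Beyond these, Lemma~\ref{l:many} shows that the $t$-th value is $O(P^{n-c}/t)$. The total is $O(P^nL^{-c})$, which proves the theorem for bounded weights.

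For $|f_i|\leq1+\Lambda$ the same bound holds with an extra factor $(\log P)^n$. This is harmless when $L\geq(\log P)^A$ and $A$ is large enough. For smaller $L$ it remains to add the sets $\fM(2^{j+1}L)\setminus\fM(2^jL)$ with $j\geq0$ and $2^jL\leq(\log P)^A$. By Lemma~\ref{l:few}(b), these contribute $O(P^{n-d}\sum_j(2^jL)^{-c})$.
\end{proof}

\begin{remark}
Lemma~\ref{l:many} is not needed when $d\leq6$. For $d=3,4,5$, all our results therefore hold with the right side of \eqref{rank} replaced by $56$, $134$ and $302$ respectively.
\end{remark}

\section{The major arcs}\label{s:major}

Until the proof of Theorem~\ref{t:main}, we keep the assumptions on $F$ from Section~\ref{s:minor}. Write
$$
N(f_1,\ldots,f_n)=\sum_{F(\x)=0}f_1(x_1)\cdots f_n(x_n)=\int_{\RR/\ZZ}S(\alpha)\d\alpha.
$$

\begin{proof}[Proof of Theorem~\ref{t:AP}]
Let $\alpha=a/q+\theta$ with $q\leq L$ and $|\theta|\leq L/(qP^d)$. Fix all variables except $x_i$; their weights have total mass $O(P^{n-1})$. Splitting $x_i$ into classes modulo $q$ and summing by parts gives $S(\alpha)\ll P^nL\|f_i\|_{\AP}$. By \eqref{count} and Theorem~\ref{t:minor},
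$$
N(f_1,\ldots,f_n)\ll P^{n-d}\big(L^3\|f_i\|_{\AP}+L^{-c}\big).
$$
We have $\|f_i\|_{\AP}\ll1$, and we may assume $f_i\neq0$. Take $L=1+\|f_i\|_{\AP}^{-1/4}$.
\end{proof}

\begin{proposition}\label{p:major}
The measures $\mu_k$ converge weakly to a finite measure $\mu$, which is nonzero if $F$ is locally soluble. Let $\phi_1,\ldots,\phi_n$ be fixed test functions, and put $f_i(x)=\Lambda(x)\phi_i(x/P,x)$ for $1\leq x\leq P$. Then
$$
N(f_1,\ldots,f_n)=P^{n-d}\int\phi_1\otimes\cdots\otimes\phi_n\d\mu+O\big(P^{n-d}(\log P)^{-A}\big).
$$
\end{proposition}

\begin{proof}
By linearity we may suppose that $\phi_1\otimes\cdots\otimes\phi_n=\psi(\mathbf t)\mathbf 1_E(\uu)$, where $\psi$ is a product of smooth functions and $E$ is a product of residue classes. Put
$$
\mathcal S(a/q)=\int_Ee(aF(\uu)/q)\d\uu,\qquad\mathcal I(\gamma)=\int_{[0,1]^n}\psi(\mathbf t)e(\gamma F(\mathbf t))\d\mathbf t.
$$
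If $q$ and $|\gamma|$ are at most a fixed power of $\log P$, the Siegel--Walfisz theorem and partial summation give, for every $K$,
\begin{equation}\label{approx}
S(a/q+\gamma P^{-d})=P^n\mathcal S(a/q)\mathcal I(\gamma)+O_K\big(P^n(\log P)^{-K}\big).
\end{equation}

As in~\cite[Section~4]{DW}, convergence of the local factors can be read off from the minor arc bound. Insert \eqref{approx} into Theorem~\ref{t:minor} on $\fM(L')\setminus\fM(L)$, with $L<L'$ fixed. Letting first $P$ and then $L'$ tend to infinity, we find that
\begin{equation}\label{tail}
\sum_{q\geq1}\ \sum_{a\in(\ZZ/q\ZZ)^\times}\int_{q\max(1,|\gamma|)>L}|\mathcal S(a/q)\mathcal I(\gamma)|\d\gamma\ll L^{-c}.
\end{equation}
The case $\psi=1$ shows that $\mathfrak S=\sum_{q,a}\mathcal S(a/q)$ converges absolutely. The term $q=1$ shows the same for $\mathfrak J=\int_\RR\mathcal I(\gamma)\d\gamma$. Now take $L$ to be a large power of $\log P$. Theorem~\ref{t:minor}, \eqref{approx} and \eqref{tail} give
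$$
N(f_1,\ldots,f_n)=\mathfrak S\mathfrak JP^{n-d}+O\big(P^{n-d}(\log P)^{-A}\big).
$$

By orthogonality and Fourier inversion,
$$
\mathfrak S=\lim_{k\to\infty}k!\vol\{\uu\in E:k!\mid F(\uu)\},\qquad\mathfrak J=\lim_{k\to\infty}\frac k2\int_{|F(\mathbf t)|\leq1/k}\psi(\mathbf t)\d\mathbf t.
$$
So $\int\psi\mathbf 1_E\d\mu_k\to\mathfrak S\mathfrak J$. The functions $\psi\mathbf 1_E$ include the constant $1$ and span a dense subspace of $C(\Omega^n)$. Hence the $\mu_k$ have a weak limit $\mu$.

For the constant function $1$, the series $\mathfrak S$ is the absolutely convergent product of the densities
$$
\lim_{l\to\infty}p^l\vol\{\uu\in(\ZZ_p^\times)^n:p^l\mid F(\uu)\}.
$$
If $F$ is locally soluble, these are positive by Hensel's lemma, and $\mathfrak J>0$ by the implicit function theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:asymptotic}]
Let $0\leq\phi\leq1$ be a test function. The weight $\Lambda(x)\phi(x/P,x)$ has $\AP$-norm $\int\phi+o(1)$. By Proposition~\ref{p:major} and Theorem~\ref{t:AP}, the integral of $\phi$ against any marginal of $\mu$ is $O((\int\phi)^\eta)$. This extends to continuous $\phi:\Omega\to[0,1]$, so the marginals are absolutely continuous.

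Given $\delta>0$, choose test functions $0\leq\phi_i\leq1$ with $\int|a_i-\phi_i|\leq\delta$. On $[1,P]$ put
$$
f_i(x)=\mathbf 1_{\cA_i}(x)\log x,\qquad g_i(x)=\Lambda(x)\phi_i(x/P,x),
$$
so that $|f_i-g_i|\leq\Lambda$. We claim that $\|f_i-g_i\|_{\AP}\leq\delta+o(1)$ along the given sequence.

By the Brun--Titchmarsh inequality, the sum of $\Lambda$ over a progression in $[1,P]$ of difference $q$ is $O(P/\varphi(q))+o(P)$. This deals with all $q$ beyond some $q_0(\delta)$. For $q\leq q_0(\delta)$, non-reduced classes contribute $o(P)$. For a progression in a reduced class, $P^{-1}\sum(f_i-g_i)$ differs by $o(1)$ from the integral of $a_i-\phi_i$ over the corresponding part of $\Omega$. This follows from the definition of a profile, and it is uniform in the endpoints because finitely many smooth functions approximate all intervals to any given accuracy. The claim follows.

Replace $f_i$ by $g_i$ one index at a time. Theorem~\ref{t:AP} and Proposition~\ref{p:major} give
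$$
\frac{N(f_1,\ldots,f_n)}{P^{n-d}}=\int\phi_1\otimes\cdots\otimes\phi_n\d\mu+O(\delta^\eta)+o(1).
$$
Since the marginals are absolutely continuous, the integral tends to $\int a_1\otimes\cdots\otimes a_n\d\mu$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $F$ is diagonal, it has more than $2^d$ nonzero coefficients, and (i) is the classical consequence of Hua's lemma and Vinogradov's estimate for Weyl sums over primes; see~\cite{H}. Otherwise (i) is Proposition~\ref{p:major} with all $\phi_i=1$, and $c_F=\mu(\Omega^n)$.

For (ii), every sequence of $P$ has a subsequence along which all the $\cA_i$ have profiles. By \eqref{dense} these satisfy $a_i\geq\delta_i$ almost everywhere, with equality if the ratios tend to $\delta_i$. Now apply Theorem~\ref{t:asymptotic}.
\end{proof}

\begin{remark}\label{r:PS}
For $0<\gamma<1$, let $\Lambda_\gamma(p)=\gamma^{-1}p^{1-\gamma}\log p$ on the Piatetski-Shapiro primes $p=\lfloor m^{1/\gamma}\rfloor$, and let $\Lambda_\gamma=0$ elsewhere. For $\gamma$ near $1$, Balog and Friedlander~\cite{BF} showed that $\sum_{x\leq X}(\Lambda_\gamma-\Lambda)(x)e(\alpha x)\ll X^{19/20}$ uniformly in $\alpha$. Hence $\|\Lambda_\gamma-\Lambda\|_{\AP}\ll P^{-1/20}$. For $F$ as in Theorem~\ref{t:AP}, rescaling the weights gives
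$$
N(\Lambda_\gamma,\ldots,\Lambda_\gamma)=N_F(P)+O\big(P^{n-d+n(1-\gamma)-\eta/20}\big).
$$
So Theorem~\ref{t:main}(i) also holds for these primes when $1-\gamma$ is small in terms of $n$ and $d$.
\end{remark}

\end{document}
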